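\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\thesection{\Roman{section}}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Gm{\mathbb G_m}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\MGL{\mathrm{MGL}}
\def\MU{\mathrm{MU}}
\def\id{\mathrm{id}}
\def\pr{\mathrm{pr}}
\def\Map{\operatorname{Map}}
\def\Tot{\operatorname{Tot}}
\def\Eq{\operatorname{Eq}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title[Affine varieties with pure cohomology]{Homotopy Types of Affine Varieties with Pure Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite connected CW complex whose cells have even dimension different from two. We prove that $K$ is homotopy equivalent to a smooth complex algebraic variety with pure cohomology if and only if $K$ is formal over $\Q$. The variety can be chosen affine, with a sum of Tate motives as its motive. The equivalence is integral and holds in all degrees. The proof attaches cells to smooth affine varieties, using a non-linear form of the Bass--Quillen theorem.
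\end{abstract}

\maketitle

\section{Introduction}

Morgan proved in [Mo] that Deligne's weight filtration [D] extends from the cohomology of a smooth complex algebraic variety to its rational homotopy type. It follows that many simply connected finite complexes are not homotopy equivalent to any smooth variety. The underlying fact is the degeneration of the weight spectral sequence. El Zein and N\'emethi [EN] gave it a geometric form: when a cycle is assembled from chains on the strata of a normal crossing divisor, every obstruction after the first can be made to vanish, and this is a consequence of algebraicity.

All these restrictions are statements over $\Q$. The question behind the present article is whether they are the only ones. A finite complex carries much more information than its rational homotopy type; already for two cells, this includes the unstable homotopy groups of spheres. Does algebraicity restrict that information too?

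We answer the question for $2$-connected complexes with even cells and varieties with trivial weight filtration. Here Morgan's condition is formality, and we show that it is sufficient.

Some cases were known. Asok, Doran and Fasel [ADF] showed that the affine quadrics of even dimension are motivic spheres. Asok, Dubouloz and {\O}stv{\ae}r [ADO] constructed smooth models of $\mathbb P^1$-suspensions. Asok, Bachmann and Hopkins [ABH] recently announced that every map between spheres is homotopic to a polynomial map between complex quadrics. Their method rests on a theorem of Bachmann and Hopkins on motivic Wilson spaces [BH], and we use both the method and that theorem. But a polynomial attaching map does not by itself give a smooth variety, and the next attaching map no longer has a sphere as its target. We are not aware of an earlier result which realizes even all the complexes $S^{2a}\cup e^{2b}$.

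The article has the following plan. In section II we introduce the ``elementary'' affine varieties, and prove that every motivic homotopy class of maps into such a variety contains a morphism. In section III we attach an arbitrary even cell to an elementary variety of a suitable kind, and obtain another one. Section IV reviews the results on algebraic cobordism which we quote. In section V we show that the attaching maps of a formal complex are motivic. Section VI puts these results together.

\subsection{} We first describe the objects and the main steps.

\subsubsection{}{\bf Even complexes and pure varieties.}
Varieties are defined over $\C$. A smooth variety $X$ has {\em pure cohomology} if $H^k(X,\Q)$ is pure of weight $k$ for all $k$. In the language of [EN], this says that all the cycles obtained as tubes over the strata of a normal crossing divisor at infinity bound rationally.

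An {\em even complex} is a finite connected CW complex with cells of even dimension only. Up to homotopy, these are the simply connected finite complexes whose homology is free and concentrated in even degrees. Such a complex is $2$-connected if and only if it has no $2$-cells.

\subsubsection{}{\bf The construction of the attaching maps.}
A formal even complex has a self-map which acts on $H_{2q}$ by $\lambda^q$, for some integer $\lambda\geq 2$. The attaching map of a $2q$-cell is then an eigenvector with eigenvalue $\lambda^q$. We lift the skeleta to motivic homotopy theory together with the self-map. The obstruction to lifting the next cell lies in a rational space on which the eigenvalue $\lambda^q$ does not occur.

\subsubsection{}{\bf The construction of the variety.}
Suppose that a skeleton is realized by an affine variety $X$. We write the next attaching map as $\alpha:S\wedge\Gm\to X$, where $S$ is an even sphere. We construct a smooth affine variety $F\simeq X\vee S$ and a morphism $\beta:F\times\Gm\to X$ which represents the projection on $X\times\Gm$, and $\alpha$ on $S\times \Gm$. Then we complete $X\times\A^N\times\Gm$ to a smooth family over $\A^1$, by adding the limit of a thin tube around the graph of $\beta$. The total space is the cone of $\alpha$. The main difficulty is that $\beta$ must be an actual morphism at every stage.

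\subsubsection{}{\bf Theorem.} {\em Let $K$ be a $2$-connected even complex.

a) $K$ is homotopy equivalent to a smooth variety with pure cohomology if and only if $K$ is formal over $\Q$.

b) If $K$ is formal, the variety $X$ can be chosen affine and rational, with motive $\bigoplus_q H_{2q}(K,\Z)\otimes\Z(q)[2q]$.

c) For this $X$ and any smooth affine $U$, every motivic homotopy class $U\to X$ contains a morphism. Every element of finite order in $\pi_m(X)$ is represented by a morphism from the quadric $z_0^2+\cdots+z_m^2=1$ to $X$.}

\vspace{2mm}

The two halves of the proof are theorems III.0 and V.2.3. A consequence for manifolds is given in VI.1.2.

\subsubsection{}{\bf Example.}
For $2\leq a<b$ and any $\alpha\in\pi_{2b-1}(S^{2a})$, the complex $S^{2a}\cup_\alpha e^{2b}$ is formal. Hence it is homotopy equivalent to a smooth affine variety. The same holds for every simply connected finite complex with the cohomology ring of a quaternionic projective space, and for the double suspension of every even complex.

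Formality is not automatic. Attach a $14$-cell to $S^4\vee S^4$ by the Whitehead product $[\iota_1,[\iota_1,[\iota_1,\iota_2]]]$. The result has trivial cup products but is not rationally a wedge of spheres, so no smooth variety with pure cohomology has this homotopy type.

\section{Algebraic Preliminaries}

\subsection{}{\bf Families of automorphisms.}

\subsubsection{}{\bf Preliminary remarks.}
A motivic homotopy class need not contain a morphism. For many homogeneous spaces it does, by Asok, Hoyois and Wendt [AHW], whose proof relies on the Bass--Quillen theorem. We replace the algebraic group by all polynomial families of automorphisms, in the spirit of the flexible varieties of [AFKKZ]. The plan of the argument (patching, monic polynomials, \'etale neighbourhoods) is that of Quillen [Q], Lindel [Li] and Vorst [Vo].

In this section $X$ is a smooth irreducible affine variety. Rings are $\C$-algebras. A {\em regular local ring} means the local ring of a smooth variety at a point, closed or not. We write $t=(t_1,\ldots,t_n)$. We use two results of [Li].

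\vspace{1mm}

(L1) If $U$ is smooth and affine, every vector bundle on $U\times\A^r$ is pulled back from $U$.

(L2) A regular local ring $R$ of positive dimension contains a localization $R_0$ of a polynomial ring over a field, with a non-zero element $f\in R_0\cap\mathfrak m_R$ such that $R_0/f=R/f$.

\subsubsection{}{\bf The definition of the equivalence.}
A {\em family} on $X$ is an automorphism $(x,a)\mapsto(\phi_ax,a)$ of some $X\times\A^r$, with $\phi_0=\id$. Families can be inverted, and composed using independent parameters.

For a ring $A$, let $\cE(A)$ be the group of all the automorphisms $\phi_a$, where $a\in A^r$ and $\phi$ is a family on $X\times\A^N$ for some $N$. It acts on
$$\tilde X(A)=X(A)\times\textstyle\bigoplus_1^\infty A,$$
and contains the translations of the second factor. Two points $x,x'\in X(A)$ are {\em equivalent}, written $x\sim x'$, if $(x,0)$ and $(x',0)$ lie in the same orbit. To {\em stabilize} means to replace $X$ by $X\times\A^N$. This does not change the equivalence classes.

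\subsubsection{}{\bf Lemma.} {\em
a) Let $Y$ be an irreducible affine variety, $0\neq g\in\cO(Y)$, and $\psi$ a family on $Y_g$ which preserves $g$. Then for large $m$ the family $\psi_{g^mb}$ extends to $Y$.

b) Let $\phi$ be a family on $X$ and $k\geq0$. There are $m\geq k$ and a family $\psi_{a,b,s}$ on $X$ such that $\psi_{a,0,s}=\id$ and, where $s$ is invertible,
$$\psi_{a,b,s}=\phi_{(a+s^mb)/s^k}\circ\phi_{a/s^k}^{-1}.$$}

\begin{proof}
a) For each of finitely many generators $y$ of $\cO(Y)$, the functions $y\circ\psi_b^{\pm1}-y$ lie in the ideal $(b)$ of $\cO(Y)_g[b]$. Substituting $g^mb$ for $b$ clears their denominators. The two extensions are inverse to each other because they are so on $Y_g$.

b) Apply a) to $Y=X\times\A^r_a\times\A^1_s$, $g=s$, and the family $\phi_{(a+b)/s^k}\phi_{a/s^k}^{-1}$.
\end{proof}

\subsubsection{}{\bf Corollary.} {\em
a) Let $A$ be a domain and $x\in X(A[t])$. If $x\sim x(0)$ over $A_{\mathfrak m}[t]$ for every maximal ideal $\mathfrak m$, then $x\sim x(0)$.

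b) Let $A\to B$ be a homomorphism and $f\in A$, with $A/f\to B/f$ onto. Every element of $\cE(B_f)$ is a product $\gamma_2\gamma_1$, where $\gamma_2$ comes from $\cE(B)$ and $\gamma_1$ from $\cE(A_f)$.}

\begin{proof}
a) After stabilizing, suppose that $x=\phi_{a(t)/f^k}\,x(0)$ over $A_f[t]$. With new variables $y,z$ we can write $a((y+f^mz)t)=a(yt)+f^mb$. By II.1.3 b),
$$x((y+f^mz)t)=\psi_{a(yt),b,f}\ x(yt).$$
This holds over $A_f[y,z,t]$, hence over $A[y,z,t]$. Finitely many such $f_i$ generate the unit ideal, so $\sum f_i^{m_i}z_i=1$ for some $z_i\in A$. Substitute the partial sums for $y$.

b) Let the element be $\phi_{a/f^k}$, with $a\in B^r$. Since $B=A+f^mB$, we can write $a=a'+f^mb$ with $a'\in A^r$. Then $\phi_{a/f^k}=\psi_{a',b,f}\,\phi_{a'/f^k}$.
\end{proof}

\subsubsection{}{\bf $J$-maps.}
For a smooth affine variety $U$, possibly disconnected, and functions $g=(g_1,\ldots,g_r)$ on it, consider the Jouanolou device
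$$J(U;g)=\{(x,p)\in U\times\A^r:\ \textstyle\sum p_ig_i(x)=1\}.$$
A {\em $J$-map} is a morphism isomorphic to a projection $J(U;g)\to U$. It is smooth, its image is the open set where the $g_i$ do not all vanish, and every $A$-point of the image lifts. Isomorphisms and the projections $J(U;g)\times\A^n\to U$ are $J$-maps.

\subsubsection{}{\bf Lemma.} {\em
a) A $J$-map $X^\sharp\to X$ sends equivalent points to equivalent points.

b) If $\pi:V\to X$ is a vector bundle and $\pi(v)\sim\pi(v')$, then $v\sim v'$.}

\begin{proof}
a) Put $\rho=\sum p_ig_i$ on $Y=X\times\A^r\times\A^N$. Dividing $p$ by $\rho$ gives an isomorphism $Y_\rho\cong X^\sharp\times\A^N\times\Gm$. A family on $X^\sharp\times\A^N$ thus gives a family on $Y_\rho$ which preserves $\rho$. By II.1.3 a) we obtain a family on $Y$ which agrees with the given one on $\{\rho=1\}$.

b) Let $\phi$ be a family on $X$, after stabilizing. By (L1) there is an isomorphism $\phi^*V\cong V$, which we normalize to be the identity for $a=0$. So $\phi$ lifts to $V$. Two $A$-points of $V$ with the same image differ by a linear combination of global sections, and the translations by these form a family.
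\end{proof}

\subsection{}{\bf Elementary varieties.}

\subsubsection{}
We call $X$ {\em elementary} if, for every regular local ring $R$ and every $n\geq0$, all the points of $X(R[t])$ are equivalent. Affine spaces are elementary. By II.1.6 b), so is a vector bundle over an elementary variety. If $X$ is elementary and $A$ is a smooth algebra, then II.1.4 a), applied on each component, gives
$$x\sim x(0)\quad\text{for all }x\in X(A[t]).$$

\subsubsection{}{\bf Proposition.} {\em
Let $X^\sharp\to X$ be a $J$-map with $X^\sharp$ elementary, and let $Z$ be the complement of its image. Assume that $Z$ has codimension $\geq2$, and that every complex point of $X$ is equivalent to a point outside $Z$. Then $X$ is elementary.}

\begin{proof}
The hypotheses are preserved by stabilization. Fix a complex point $x_0\notin Z$. By II.1.6 a), for every regular local ring $R$:
$$\text{every point of $(X-Z)(R[t])$ is equivalent to $x_0$.}\leqno(*)$$

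{\em Step 1. After stabilizing, any finite set of scheme-theoretic points of $X$ can be moved off $Z$ by an element of $\cE(\C)$.}

It suffices to move one complex point in the closure of each. Choose a family which does this for each point separately, and compose these families. For each point the suitable parameters form a non-empty open set, and these sets intersect.

Applying this to the image of the closed point, and using $(*)$, we see that every point of $X(R)$ is equivalent to $x_0$.

\vspace{1mm}

{\em Step 2. After stabilizing, there is a family $\Theta$ such that $\{a:\Theta_ax\in Z\}$ has codimension $\geq2$ for every complex point $x$.}

Apply step 1 to the local rings of $X$, and spread out to a finite open covering. After stabilizing, we obtain families $\phi^1,\ldots,\phi^l$ such that the images of the maps $a\mapsto\phi^i_ax_0$ cover $X$. One of these maps, say the first, is dominant. Put $\theta=\phi^1(\phi^1)^{-1}\cdots(\phi^l)^{-1}$, with independent parameters. Then $a\mapsto\theta_ax$ is dominant, hence generically smooth, for every $x$.

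Take $\Theta=\theta\theta$. The map $(a_1,a_2)\mapsto\theta_{a_2}\theta_{a_1}x$ is smooth wherever it is smooth in one of the two variables. Its non-smooth locus therefore lies over a proper closed set of values of $a_1$, and is a proper closed subset for each fixed $a_1$. So this locus has codimension $\geq2$, and so has the inverse image of $Z$.

\vspace{1mm}

{\em Step 3. Let $n=1$, $x\in X(R[t])$, and let $h\in R[t]$ be monic. If $x\sim x_0$ over $R[t]_h$, then $x\sim x_0$ over $R[t]$.}

Let $\kappa$ be the residue field of $R$. By step 1 we may assume that $x$ maps the zeros of $h$ in $\A^1_\kappa$ outside $Z$. After stabilizing, $x=c(a/h^k)$, where $a\in R[t]^r$ and $c(b)=\phi_bx_0$ for a family $\phi$. Replace $\phi$ by $\Theta\phi$ and extend $a$ by zeros. Then $c^{-1}(Z)$ has codimension $\geq2$ in $\A^r$.

For $v\in\C[t]^r$ put $x_v=\psi_{a,hv,h}\,x$, with $\psi$ as in II.1.3 b). This point of $X(R[t])$ is equivalent to $x$. It agrees with $x$ on $\{h=0\}$, and elsewhere
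$$x_v=c\big((a+h^{m+1}v)/h^k\big).$$
Fix $d>\max(0,\deg a)$ and take $v$ general of degree $d$. We claim that $x_v^{-1}(Z)$ is empty; then $(*)$ finishes the step.

Let $P\neq0$ be a polynomial vanishing on $c^{-1}(Z)$. Its form of highest degree does not vanish at the leading coefficient of $v$. So the numerator of $P((a+h^{m+1}v)/h^k)$ has its leading coefficient in $\C^*$. Hence $x_v^{-1}(Z)$ is finite over $R$, and it suffices to show that its closed fibre is empty.

Let $\tau\in\bar\kappa$ with $h(\tau)\neq0$. The vectors $v\in\bar\kappa[t]^r$ of degree $\leq d$ with $x_v(\tau)\in Z$ form a set of codimension $\geq2$. The union of these sets over all $\tau$ lies in a proper closed subset. A general complex $v$ avoids it, since the complex points are Zariski dense. The zeros of $h$ were dealt with at the start.

\vspace{1mm}

{\em Step 4. The case where $R$ is a field.}

Let $x\in X(R[t])$. By step 1 for the field $R(t)$, we have $x\sim x_0$ over $R[t]_h$ for some $h\neq0$. After a linear change of variables, $h$ is monic in $t_n$. Step 3 for the local rings of $R[t_1,\ldots,t_{n-1}]$, together with II.1.4 a), gives $x\sim x|_{t_n=0}$. Conclude by induction on $n$.

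\vspace{1mm}

{\em Step 5. The case where $R$ is a localization of a polynomial ring $A$ over a field.}

By step 1 we may assume that $x(0)=x_0$. The point $x$ is defined over some $A_f[t]\subset R[t]$. Then $x(f^mt)$ is defined over $A[t]$ for large $m$, and it is equivalent to $x_0$ by step 4. Substitute $t/f^m$ for $t$.

\vspace{1mm}

{\em Step 6. The general case.}

We use induction on $\dim R$. Take $R_0$ and $f$ as in (L2). The local rings of $R_f$ have smaller dimension, so $x\sim x(0)\sim x_0$ over $R_f[t]$, by II.1.4 a) and step 1. By II.1.4 b), after stabilizing, $x=\gamma_2\gamma_1x_0$ with $\gamma_2\in\cE(R[t])$ and $\gamma_1\in\cE((R_0)_f[t])$. The coordinates of the point $\gamma_2^{-1}x=\gamma_1x_0$ lie in
$$R[t]\cap(R_0)_f[t]=R_0[t].$$
This point is equivalent to $x_0$ by step 5.
\end{proof}

\subsection{}{\bf Homotopy classes of morphisms.}

\subsubsection{}
We write $[U,X]$ for the set of maps in the motivic homotopy category of Morel and Voevodsky [MV] over $\C$. In the rest of this section and in section III, the word ``homotopic'' and the sign $\simeq$ refer to this category.

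\subsubsection{}{\bf Theorem.} {\em
If $X$ is elementary and $U$ is smooth and affine, then $X(U)/\!\sim\ \to[U,X]$ is a bijection.}

\begin{proof}
Let $\Delta^\bullet$ be the algebraic simplices. By II.2.1, $X(U)/\!\sim$ is the set of components of the simplicial set $X(U\times\Delta^\bullet)$. By [AHW, \S2.1], this set equals $[U,X]$ provided the following holds. For every \'etale map $A\to B$ of smooth algebras and every $f\in A$ with $A/f=B/f$, the square of the simplicial sets $X(C[\Delta^\bullet])$, for $C=A,A_f,B,B_f$, is homotopy cartesian.

We may replace $X$ by $\tilde X$. Denote the four simplicial sets by $\tilde X_0,\tilde X_1,\tilde X_2,\tilde X_{12}$. The first is the strict fibre product of the others, because $\tilde X$ is a Nisnevich sheaf.

Put $\Pi(C)=\{\gamma\in\cE(C[s]):\gamma(0)=1\}$. Let $\Pi_1,\Pi_2,\Pi_{12}$ be the simplicial groups $\Pi(C[\Delta^\bullet])$ for $C=A_f,B,B_f$. They are contractible, by rescaling $s$. They act on $\tilde X_1,\tilde X_2,\tilde X_{12}$ through $\gamma\mapsto\gamma(1)$, which maps $\Pi(C)$ onto $\cE(C)$. By II.2.1 every simplex is in the orbit of a degenerate vertex. So each component of these simplicial sets is a homogeneous space.

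Homogeneous spaces of simplicial groups are Kan complexes, and equivariant maps between them are Kan fibrations. In particular
$$\Pi_{12}\times\tilde X_{12}\to\tilde X_{12}\times\tilde X_{12},\qquad(\gamma,x)\mapsto(x,\gamma x),$$
is a fibration. By base change and projection, so is the action map $\Pi_{12}\times\tilde X_1\to\tilde X_{12}$. The homotopy fibre product is therefore
$$P=\{(\gamma,x_1,x_2)\in\Pi_{12}\times\tilde X_1\times\tilde X_2:\ \gamma x_1=x_2\}.$$
The group $\Pi_1\times\Pi_2$ acts on $P$, over the action $\gamma\mapsto\gamma_2\gamma\gamma_1^{-1}$ on $\Pi_{12}$. The latter action is transitive. Indeed $\gamma=\gamma_2\gamma_1$ by II.1.4 b), and we can replace the factors by $\gamma_2\gamma_2(0)^{-1}$ and $\gamma_1(0)^{-1}\gamma_1$. Hence $P\to\Pi_{12}$ is a fibre bundle. Its base is contractible and its fibre over $1$ is $\tilde X_0$.
\end{proof}

\section{Cell complexes and their affine models}

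Write $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$. A {\em motivic even complex} will mean a pointed motivic space obtained from a point by taking finitely many successive cones of maps from spheres $S^{2q-1,q}$ with $q\geq2$. It is $\A^1$-simply connected by Morel's connectivity theorem [Mr].

\vspace{2mm}

\noindent III.0. {\bf Theorem.} {\em Every motivic even complex is equivalent to a smooth affine variety which is rational and elementary.}

\vspace{2mm}

The proof has three parts.

1) We construct a smooth affine model, called a tube, for a certain homotopy pushout. It is an affine modification in the sense of [KZ]. The deformation spaces of [ADO] correspond to a fixed centre; our centre is allowed to escape to infinity.

2) We show that a tube becomes a vector bundle where its centre can be straightened by an automorphism.

3) We deduce that the tube which attaches a cell satisfies the hypotheses of II.2.2.

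\subsection{}{\bf Tubes.}

\subsubsection{}
Let $X$ and $F$ be smooth and affine, with $X$ irreducible. The components of $F$ may have different dimensions. Let $u$ be the coordinate of $\Gm\subset\A^1$, and let
$$\iota:\Gamma=F\times\Gm\hookrightarrow Y=X\times\A^N\times\Gm$$
be a closed embedding over $\Gm$, with ideal $I$. Denote its first component by $\beta:F\times\Gm\to X$, and put $\bar\Gamma=F\times\A^1$.

A {\em lattice} is a finitely generated projective $\cO(\bar\Gamma)$-submodule $\Lambda\subset I/I^2$ with $\Lambda[1/u]=I/I^2$. Since $K_0(\bar\Gamma)\to K_0(\Gamma)$ is onto, a lattice exists after increasing $N$ and extending $\iota$ by zeros.

Choose three finite sets of functions on $Y$:

-- functions $z$, including $u$, whose restrictions generate the algebra $\cO(\bar\Gamma)$;

-- functions $y$ in $I$, whose classes generate $\Lambda$;

-- generators $e$ of the ideal $I$, such that $\cO(Y)=\C[z,e,1/u]$.

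\noindent Define
$$A_L=\C[z,\ u^{-3L}y,\ u^{-2L}e]\subset\cO(Y),\qquad T=\Spec A_L.$$
We call $T$ a {\em tube of type} $(X,F,\beta)$. The open set $\{u\neq0\}$ of $T$ is $Y$. We denote by $T_0$ the divisor $u=0$. Restriction to $\Gamma$ maps $A_L$ onto $\cO(\bar\Gamma)$, so $\bar\Gamma$ is a closed subvariety of $T$.

All statements about tubes are meant for sufficiently large $L$. For each tube only finitely many of them will be used.

\subsubsection{}{\bf Lemma.} {\em
a) $A_L$ depends only on $\iota$, $\Lambda$ and $L$.

b) $T$ is smooth over $\A^1$, and $T_0$ is a vector bundle over $F$ with zero section $\bar\Gamma\cap T_0$.

c) $T$ is the homotopy pushout of $X\times\Gm\xleftarrow{(\beta,u)}F\times\Gm\xrightarrow{\pr}F$.}

\begin{proof}
Fix $a\in\cO(Y)$. Below, $c$ is a constant independent of $L$. We have $a\in u^{-c}A_L$, and we obtain successively:

(i) if $a\in I^2$, then $a\in u^{4L-c}A_L\subset u^{3L+1}A_L$;

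(ii) if $a\in I$ has its class in $\Lambda$, then $a\equiv\sum b_i(z)y_i$ modulo $I^2$, so $a\in u^{3L}A_L$;

(iii) if $a\in I$, then $a\in u^{3L-c}A_L\subset u^{2L+1}A_L$;

(iv) if $a|_\Gamma\in\cO(\bar\Gamma)$, then $a\equiv b(z)$ modulo $I$, so $a\in A_L$.

\noindent Applying (ii)--(iv) to a second choice of $z,y,e$ proves a).

b) By (iii), the algebra $A_L/u$ is generated by $z$ and $u^{-3L}y$. The finitely many relations among the $z$ which define $\cO(F)$ hold in it, by (iii). The linear relations among the classes of the $y$ hold among the $u^{-3L}y$, by (i). So $T_0$ is a closed subscheme of the vector bundle $\Spec\Sym(\Lambda/u\Lambda)$ over $F$, and it contains the zero section.

Every connected component of this bundle is smooth of dimension $\dim Y-1$. The divisor $T_0$ meets each of them and has the same pure dimension. Hence $T_0$ is the whole bundle. Thus $T\to\A^1$ is flat with smooth fibres.

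c) Consider $Y\sqcup_\Gamma\bar\Gamma\to T$ as a map of motivic spaces over $\A^1$. Over $\Gm$ it is the identity of $Y$. Over $0$ it is the zero section $F\to T_0$. By the gluing theorem [MV, \S3, Theorem 2.21] it is an equivalence over $\A^1$, hence also over $\C$.
\end{proof}

\subsection{}{\bf Changing the data.}

\subsubsection{}{\bf Lemma.} {\em
Let $X$ be elementary and $T$ a tube of type $(X,F,\beta)$.

a) Let $\iota':F\times\Gm\hookrightarrow X\times\A^{N'}\times\Gm$ be a closed embedding over $\Gm$ whose first component is homotopic to $\beta$. Then some $T\times\A^n$ is isomorphic, compatibly with $\bar\Gamma$, to a tube for $\iota'$ extended by zeros.

b) Suppose that $\pi:F\to X$ is a vector bundle and $\beta\simeq\pi\circ\pr$, or that $X$ and $F$ are affine spaces. Then some $T\times\A^n$ is a vector bundle over $F\times\A^1$, with zero section $\bar\Gamma$.}

\begin{proof}
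a) Extending $\iota$ by a zero coordinate, and adding this coordinate to the lattice, replaces $T$ by $T\times\A^1$. By III.1.2 a), it suffices to carry $\iota$ to $\iota'$ by an automorphism over $\Gm$ after such extensions; we then transport the lattice.

Fix a closed embedding $w:F\hookrightarrow\A^m$, add $m$ coordinates, and extend the functions $w$ from $\Gamma$ to $Y$. Translating the new coordinates by these functions makes them equal to $w$ on $\Gamma$. Next, translating $\A^N$ by functions of $w$ and $u$ makes that component zero. Thus $\iota$ becomes $(\beta(w,u),0,w,u)$. In the same way $\iota'$ becomes $(\beta'(w,u),0,w,u)$.

By II.3.2, $(\beta',0)=\phi_a(\beta,0)$ for a family $\phi$ and functions $a$ on $F\times\Gm$. Extend $a$ to $\A^m\times\Gm$. Then $\phi_{a(w,u)}$ is the required automorphism.

b) In the first case, choose $\iota'$ by embedding $F$ as a direct summand of a trivial bundle on $X$. In the second, choose it linear. Then $Y$ is a vector bundle over $\Gamma$, with $\Gamma$ as zero section. Take for $z$ functions pulled back from $\bar\Gamma$, and for $y=e$ linear forms. This gives $A_L=\Sym(u^{-3L}\Lambda)$.
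\end{proof}

\subsubsection{}{\bf Lemma.} {\em
Let $T$ be a tube of type $(X,F,\beta)$.

a) A $J$-map $j:F^\sharp\to F$ induces a $J$-map $T^\sharp\to T$, where $T^\sharp$ is a tube of type $(X,F^\sharp,\beta\circ(j\times\id))$. This map extends $j\times\id:\bar\Gamma^\sharp\to\bar\Gamma$. Its image contains $Y$, and $T^\sharp_0=(T_0\times_FF^\sharp)\times\A^1$.

b) Let $X^\flat\to X$ be a $J$-map, and let $\beta$ be constant with value $x_0$ in its image. Then there is a $J$-map $T^\flat\to T$ which maps $T^\flat_0$ onto $T_0$, where $T^\flat$ is a tube of type $(X^\flat,F\times\A^{r-1},\beta^\flat)$ for some $r$ and $\beta^\flat$.}

\begin{proof}
a) Let $F^\sharp=J(F;g)$. Extend the $g_i$ to $Y$; they lie in $A_L$ by (iv). Put $\varepsilon=\sum p_ig_i-1$ on $Y\times\A^r$. The ideal $(I,\varepsilon)$ defines $F^\sharp\times\Gm$. Take the lattice generated by $\Lambda$ and $\varepsilon$, and the three sets $(z,p)$, $(y,\varepsilon)$, $(e,\varepsilon)$. The resulting ring is $A_L[p,u^{-3L}\varepsilon]$.

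It is a quotient of $A_L[p,v]/(\varepsilon-u^{3L}v)$, and the two rings agree after inverting $u$. The second ring is smooth over $A_L$, so it has no $u$-torsion, and they are equal. Thus $T^\sharp=J(T;g,-u^{3L})$, and the assertions follow.

b) Let $X^\flat=J(X;g)$. The inverse image of $\Gamma$ in $X^\flat\times\A^N\times\Gm$ is $\Gamma\times\{p:\sum p_ig_i(x_0)=1\}$. Use the pulled back lattice and the sets $(z,p)$, $y$, $e$. The same argument gives $T^\flat=J(T;g)$. By (iii), $g=g(x_0)\neq0$ on $T_0$.
\end{proof}

\subsubsection{}{\bf Charts.}
A {\em chart} of a smooth affine variety $U$ is a composite of $J$-maps
$$\A^n=U_0\to U_1\to\cdots\to U_k=U.$$
Its image is open. We call $X$ {\em admissible} if it has a chart in which all the terms, including $X$, are elementary and $\A^1$-simply connected.

A vector bundle over an admissible variety is admissible: pull it back along the chart, and use (L1) and II.2.1. If $X$ is $\A^1$-simply connected, then $[\A^m\times\Gm,X]$ is a point, because $\Gm$ has Nisnevich cohomological dimension one.

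\subsubsection{}{\bf Lemma.} {\em
If $X$ is admissible, every tube $T$ of type $(X,\A^m,\beta)$ has a chart whose image contains $T_0$.}

\begin{proof}
We use induction on the length $k$ of the given chart of $X$. If $k=0$, some $T\times\A^n$ is an affine space, by III.2.1 b) and (L1).

Otherwise let $X^\flat\to X$ be the last $J$-map of the chart. The morphism $\beta$ is homotopic to a constant in its image. By III.2.1 a) we may assume that it is equal to this constant. Now apply III.2.2 b), and the induction hypothesis for $T^\flat$.
\end{proof}

\subsection{}{\bf Attaching a cell.}

\subsubsection{}
Fix an admissible variety $X$. Let $F$ be smooth and affine, with a class $i\in[X,F]$. We say that $(F,i)$ has {\em level} $l$ if:

\vspace{1mm}

(A) there are a vector bundle $\pi:V\to X$ and a $J$-map $j:V\to F$ with $j\simeq i\circ\pi$, and the complement $Z$ of the image of $j$ has codimension $\geq l$;

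(B) $F$ has a chart whose image contains $Z$.

\vspace{1mm}

\noindent The disjoint union of $X$ and a point represents $X\vee S^{0,0}$ and has level $0$.

\subsubsection{}{\bf Proposition.} {\em
Let $S=S^{2l,l}$. Suppose that $F\simeq X\vee S$, with the inclusion of $X$, has level $l$. Then the cone of any pointed map $\alpha:S\wedge\Gm\to X$ is equivalent to a tube $T$ over $X$ which, with the inclusion of $X$ in the cone, has level $l+1$.}

\begin{proof}
Consider the class $F\times\Gm\to X$ given by the projection on $X\times\Gm$, and by $S\times\Gm\to S\wedge\Gm\xrightarrow{\alpha}X$ on $S\times\Gm$. By II.3.2 it contains a morphism $\beta$. Embed $F$ in a large $\A^N$, and let $T$ be a tube for the graph of $\beta$.

We compute the pushout III.1.2 c) in two stages. Collapsing $X\times\Gm$ to $X$ shows that $T$ is the pushout of
$$X\longleftarrow S\wedge(\Gm)_+\longrightarrow S.$$
The left arrow is $\alpha$ composed with $S\wedge(\Gm)_+\to S\wedge\Gm$. The latter is the cofibre of the section of the right arrow at $1\in\Gm$. So the pushout of $S\wedge\Gm\leftarrow S\wedge(\Gm)_+\to S$ is a point, and $T$ is the cone of $\alpha$. The inclusion $i':X\to T$ is $x\mapsto(x,0,1)\in Y$.

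(A) Apply III.2.2 a) to $j:V\to F$. We obtain a $J$-map $T^\sharp\to T$ whose image has complement $Z'=T_0\times_FZ$, of codimension $\geq l+1$. Since $\beta\circ(j\times\id)\simeq\pi\circ\pr$, lemma III.2.1 b) shows that some $V'=T^\sharp\times\A^n$ is a vector bundle over $V\times\A^1$. Now $V\times\A^1$ is a direct summand of a trivial bundle on $X$, so by (L1) every vector bundle on it comes from $X$. Hence the composite $\pi':V'\to X$ is a vector bundle.

The inclusion $V\times\{1\}\subset V'$ is an equivalence. On it, the $J$-map $V'\to T$ lands in $Y$ and is homotopic to $i'\circ\beta(j(\cdot),1)\simeq i'\circ\pi$. So this $J$-map is homotopic to $i'\circ\pi'$.

(B) Apply III.2.2 a) successively to the $J$-maps of a chart $\A^m\to F$ which covers $Z$. We obtain a composite of $J$-maps $T''\to T$, where $T''$ is a tube of type $(X,\A^m,\beta'')$ and the image of $T''_0$ contains $Z'$. Compose it with the chart given by III.2.4.
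\end{proof}

\subsubsection{}{\bf Proof of theorem III.0.}
We show by induction on the number of cells that there is a rational admissible model. A point is one. Let $X$ be rational and admissible, and let $\alpha:S^{2q-1,q}\to X$, with $q\geq2$.

Start from $X\vee S^{0,0}$ and apply III.3.2 to constant maps $q-1$ times. This gives a model of $X\vee S^{2q-2,q-1}$ of level $q-1$. Apply III.3.2 once more, to $\alpha$. We obtain a model $T$ of the cone of $\alpha$, of level $q$. It is birational to $X\times\A^{N+1}$, hence rational.

Let $V\to T$ and $Z$ be as in (A). Then $V$ is admissible and $Z$ has codimension $\geq2$. By II.1.6 a), all the complex points in the image of the chart of (B) are equivalent. This image is open and contains $Z$. Hence every complex point of $T$ is equivalent to one outside $Z$. By II.2.2, $T$ is elementary. It is $\A^1$-simply connected, and the chart of $V$ followed by $V\to T$ shows that it is admissible. \qed

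\section{Review of the resolution by Wilson spaces}

\subsection{}
We work in the $\infty$-categories of pointed motivic spaces and of motivic spectra over $\C$.

\subsubsection{}{\bf Notations.}
Complex realization is denoted by $|\cdot|$. It preserves colimits and finite products, and sends a smooth variety to its complex points. It sends the algebraic cobordism spectrum $\MGL$ to $\MU$, and $H\Z$ to $H\Z$ (see [Le]). Consider the monads
$$\cW\cY=\Omega^\infty(\MGL\wedge\cY),\qquad\cH\cY=\Omega^\infty(H\Q\wedge\cY).$$
An {\em even sum} of copies of a spectrum $E$ is a sum of spectra $\Sigma^{2w,w}E$ with $w\geq2$, in which each $w$ occurs finitely often. A space $\cY$ is {\em pure} if $H\Z\wedge\cY$ is, as a module, an even sum of copies of $H\Z$. We define {\em $\Q$-pure} in the same way with $H\Q$.

We have $H^{i}(\C,\Z(j))=0$ for $j<0$ and for $i>j$. Hence the attaching maps of a motivic even complex vanish on motives, and such a complex is pure. For the same reason, module maps between even sums of copies of $H\Q$ correspond bijectively to the graded linear maps which they induce after realization.

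\subsubsection{}{\bf Facts.} We quote the following results.

\vspace{1mm}

a) (Hopkins--Morel, Hoyois [Ho], Spitzweck [Sp].) {\em The slice filtration $f_k\MGL$ has quotients $\Sigma^{2k,k}H\Z\otimes\pi_{2k}\MU$, and $\Sigma^{-2k,-k}f_k\MGL$ is very effective.} In particular $f_k\MGL$ is $k$-connective and its realization is $2k$-connective. Rationally the filtration splits.

b) (Voevodsky [V].) {\em The realization of $K(\Z(w),2w)$ is $K(\Z,2w)$.}

c) (Suslin [Ss].) {\em For $j\geq0$, realization $R\Gamma(\C,\Z(j))\to\Z$ is a quasi-isomorphism modulo every prime.}

d) (Bachmann--Hopkins [BH]; see also [ABH, \S1].) {\em The motive of the Wilson space $W_w=\Omega^\infty\Sigma^{2w,w}\MGL$ is a direct sum of motives $\Z(a)[2a]$.} This is Hopkins' Wilson space hypothesis, stated in [B+, Conjecture 1.6]. We need it only for $w\geq2$.

e) (Bachmann--Engelmann--Mattis [BEM].) {\em If $\cX$ is connected, nilpotent and $2$-effective, then $\cX\to\Tot\cW^{\bullet+1}\cX$ is an equivalence.} This applies to motivic even complexes. The analogous statement for $\MU$ and simply connected spaces is classical [BCM].

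\subsubsection{}{\bf Lemma.} {\em
Let $E$ be an even sum of copies of $\MGL$, $\MGL_\Q$ or $H\Q$. Then $|\Omega^\infty E|\to\Omega^\infty|E|$ is an equivalence.}

\begin{proof}
The assertion holds for $\Sigma^{2w,w}H\Z$ by b). Let $E'\to E\to E''$ be a cofibre sequence of $1$-connective effective spectra. Then $\Omega^\infty E''$ is the bar construction for the action of $\Omega^\infty E'$ on $\Omega^\infty E$. So the realizations of these three spaces form a fibre sequence. By a), the assertion follows for $\Sigma^{2w,w}(\MGL/f_k\MGL)$.

If $E'$ is $k$-connective, then $\Omega^\infty E'$ is a $k$-fold bar construction, so its realization is $(k-1)$-connected. Letting $k$ grow, we obtain the assertion for $\Sigma^{2w,w}\MGL$. It passes to finite sums, filtered colimits and retracts.
\end{proof}

\subsubsection{}{\bf Lemma.} {\em
a) If $\cY$ is pure, then $E=\MGL\wedge\cY$ is an even sum of copies of $\MGL$, and $\cW\cY$ is pure.

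b) For such $E$, the map $\Omega^\infty E\to\Omega^\infty E_\Q$ is an equivalence after smashing with $H\Q$.

c) If $\cY$ is $\Q$-pure, so is $\cH\cY$.}

\begin{proof}
a) We lift each generator $S^{2w,w}\to H\Z\wedge\cY$ along the slice tower of $\MGL$. The obstructions lie in sums of groups $H^{2j+1}(\C,\Z(j))=0$, and the tower converges by connectivity. We obtain a module map from an even sum of copies of $\MGL$ to $E$. Its cofibre is connective and is killed by $H\Z\wedge_{\MGL}-$. Since the fibre of $\MGL\to H\Z$ is $1$-connective, the cofibre is zero.

By IV.1.3, $|W_w|$ is $(2w-1)$-connected with finitely generated homology groups. So $W_w$ is pure by d), with summands of weight $\geq w$. The space $\cW\cY$ is a weak product of spaces $W_w$ in which each $w$ occurs finitely often. Hence it is pure.

b) The space $\Omega^\infty E_\Q$ is the colimit of $\Omega^\infty E$ along the multiplications by positive integers. These are isomorphisms on the rational homology of the connected $H$-space $|\Omega^\infty E|$. By purity, they are equivalences on $H\Q\wedge\Omega^\infty E$.

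c) The space $K(\Q(w),2w)$ is a retract of $\Omega^\infty\Sigma^{2w,w}\MGL_\Q$, so it is $\Q$-pure by b). Again $\cH\cY$ is a weak product of such spaces.
\end{proof}

\section{Constructing the attaching maps}

We now compare motivic and ordinary maps from spheres to a motivic even complex. The comparison through Wilson spaces in V.1 follows the method of [ABH]. In V.2 we remove the remaining rational obstruction by an argument with eigenvalues, of the kind used by Deligne and by Sullivan [Su].

\subsection{}{\bf The fibre of realization.}

\subsubsection{}
Fix $q\geq3$ and put $S=S^{2q-2,q}$. This is a simplicial suspension. Define
$$\Phi(\cY)=\text{homotopy fibre of }\ \Map_*(S,\cY)\to\Map_*(S^{2q-2},|\cY|).$$
It is a loop space, functorial in $\cY$ and for self-maps of $S$. There is a natural fibre sequence
$$\Map_*(S^{2q-1,q},\cY)\to\Map_*(S^{2q-1},|\cY|)\to\Phi(\cY).\leqno(**)$$

\subsubsection{}{\bf Lemma.} {\em
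a) If $E$ is an even sum of copies of $\MGL$, then $\Phi(\Omega^\infty E)\to\Phi(\Omega^\infty E_\Q)$ is an equivalence.

b) If $\cY$ is $\Q$-pure, there is a natural isomorphism
$$\pi_i\Phi(\cH\cY)=\bigoplus_{w>q}H_{2w}(|\cY|,\Q)\otimes P_{i,w},$$
where the $\Q$-vector spaces $P_{i,w}$ do not depend on $\cY$.}

\begin{proof}
For a motivic spectrum $E$, let $D(E)$ be the cofibre of realization on the spectra of maps from $S$. By IV.1.3, $\pi_i\Phi(\Omega^\infty E)=\pi_{i+1}D(E)$ for $i\geq0$ in all the cases considered. With $j=w-q$,
$$D(\Sigma^{2w,w}H\Z)=\operatorname{Cone}\big(R\Gamma(\C,\Z(j))\to\Z\big)[2j+2].$$
For $j<0$ this is $\Z$ in degree $2j+2\leq0$. For $j=0$ it vanishes. For $j>0$ its homotopy groups are uniquely divisible, by IV.1.2 c). Tensoring with $\Q$ gives b).

Let $E$ be as in a). The homotopy of $D(E/f_qE)$ lies in degrees $\leq0$. So $\pi_iD(E)=\pi_iD(f_qE)$ for $i\geq1$. Each $D(f_qE/f_kE)$ has uniquely divisible homotopy groups, and the connectivity of $D(f_kE)$ tends to infinity with $k$. Hence $\pi_iD(E)$ is uniquely divisible for $i\geq1$. Finally $D(E_\Q)=D(E)\otimes\Q$.
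\end{proof}

\subsubsection{}{\bf Proposition.} {\em
For a motivic even complex $\cX$, the natural map $\Phi(\cX)\to\Tot\Phi(\cH^{\bullet+1}\cX)$ is an equivalence.}

\begin{proof}
We show that the three other arrows of the following square are equivalences.
$$\begin{array}{ccc}
\Phi(\cX)&\longrightarrow&\Tot_b\,\Phi(\cH^{b+1}\cX)\\[1mm]
\big\downarrow&&\big\downarrow\\[1mm]
\Tot_a\,\Phi(\cW^{a+1}\cX)&\longrightarrow&\Tot_{a,b}\,\Phi(\cH^{b+1}\cW^{a+1}\cX)
\end{array}$$

By IV.1.3 and IV.1.4 a), the realization of $\cW^{\bullet+1}\cX$ is the $\MU$-resolution of $|\cX|$. Both resolutions converge by IV.1.2 e). This gives the left arrow.

The functor $\cH$ factors through $\cY\mapsto\MGL\wedge\cY$, because $H\Q$ is an $\MGL$-module. After applying the latter functor, $\cX\to\cW^{\bullet+1}\cX$ becomes a split cosimplicial object. Every functor preserves split totalizations. This gives the right arrow.

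Fix $a$ and write $\cW^{a+1}\cX=\Omega^\infty E$. By V.1.2 a) and IV.1.4 b), replacing $E$ by $E_\Q$ changes neither $\Phi(\Omega^\infty E)$ nor any $\cH^{b+1}\Omega^\infty E$. But $E_\Q$ is an $H\Q$-module, so the $\cH$-resolution of $\Omega^\infty E_\Q$ is split. This gives the lower arrow.
\end{proof}

\subsection{}{\bf Attaching maps as eigenvectors.}

\subsubsection{}
Fix an integer $\lambda\geq2$. A pointed self-map $\sigma$ of a space is a {\em scaling} if it acts on $H_{2w}(-,\Q)$ by $\lambda^w$ for all $w$. A self-map of a motivic space is a scaling if its realization is one.

Let $\sigma$ be a scaling of a motivic even complex $\cX$. Let $\delta$ be the self-map of $S$ of degree $\lambda^q$ in a simplicial suspension coordinate. Both $\sigma$ and $\delta$ act on the terms of $(**)$. For any of these terms $B$, let $\Eq(B)$ be the homotopy equalizer of the two actions. Its points are the pairs consisting of a point $b\in B$ and a path from $\sigma_*b$ to $\delta^*b$.

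\subsubsection{}{\bf Proposition.} {\em
Realization induces an equivalence
$$\Eq\Map_*(S^{2q-1,q},\cX)\to\Eq\Map_*(S^{2q-1},|\cX|).$$}

\begin{proof}
Homotopy equalizers commute with homotopy limits. By $(**)$ and V.1.3, it suffices to show that $\Eq\Phi(\cH\cY)$ is contractible for $\cY=\cH^b\cX$, $b\geq0$.

These spaces $\cY$ are $\Q$-pure by IV.1.4 c). By IV.1.3, the rational homology of $|\cH\cY|$ is the symmetric algebra on $\tilde H_*(|\cY|,\Q)$. So, by induction on $b$, $\sigma$ induces a scaling of each $\cY$.

Both $\sigma_*$ and $\delta^*$ are infinite loop maps of $\Phi(\cH\cY)$, so their equalizer is the fibre of their difference. On the summand of index $w$ in V.1.2 b), this difference is multiplication by $\lambda^w-\lambda^q$. It is invertible because $w>q$.
\end{proof}

\subsubsection{}{\bf Theorem.} {\em
Every formal $2$-connected even complex $K$ is the realization of a motivic even complex.}

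\begin{proof}
By Shiga [Sh], following Sullivan [Su, \S12], a formal simply connected finite complex has a self-map which acts on $H^k(-,\Q)$ by $r^k$, for some integer $r\geq2$. So $K$ has a scaling $\sigma$, with $\lambda=r^2$. We may take it cellular.

Let $K_q$ be the $2q$-skeleton. We construct by induction a motivic even complex $\cX_q$ with a self-map $\sigma_q$, whose realization is equivalent to $(K_q,\sigma)$ as a space with a self-map. The skeleton $K_2$ is a wedge of $4$-spheres. We take for $\cX_2$ the corresponding wedge of spheres $S^{4,2}$, with degree $\lambda^2$ on each.

Let $q\geq3$. Let $\chi:(D^{2q},S^{2q-1})\to(K_q,K_{q-1})$ be the characteristic map of a cell, with attaching map $\alpha$. By the relative Hurewicz theorem, $\sigma$ acts by $\lambda^q$ on $\pi_{2q}(K_q,K_{q-1})$. So $\sigma\circ\chi$ is homotopic, as a map of pairs, to $\chi$ composed with the cone on the map of degree $\lambda^q$. On the boundary this homotopy is a path $\eta$ from $\sigma_*\alpha$ to $\delta^*\alpha$.

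The pairs $(\alpha,\eta)$, one for each cell, are points of $\Eq\Map_*(S^{2q-1},K_{q-1})$. The self-map of the cone $K_q$ which they define is homotopic to $\sigma$ relative to $K_{q-1}$.

By V.2.2, each $(\alpha,\eta)$ is joined by a path to the realization of a point $(\alpha',\eta')$ of $\Eq\Map_*(S^{2q-1,q},\cX_{q-1})$. Let $\cX_q$ be the cone of the maps $\alpha'$. Let $\sigma_q$ be the self-map defined by $\sigma_{q-1}$, $\delta$ and the $\eta'$. Since realization preserves cones, $(\cX_q,\sigma_q)$ realizes $(K_q,\sigma)$.
\end{proof}

\section{The topology of the varieties}

\subsection{}{\bf The main theorem and its limits.}

\subsubsection{}{\bf Proof of theorem I.1.4.}
A smooth variety with pure cohomology is formal; this follows from [Mo], see also [CH].

Conversely, let $K$ be formal. By V.2.3, $K\simeq|\cX|$ for a motivic even complex $\cX$. By III.0, $\cX$ is equivalent to a rational elementary affine variety $X$. Hence $X(\C)$ is homotopy equivalent to $K$. By IV.1.1 the motive of $X$ has one summand $\Z(q)[2q]$ for each $2q$-cell of $K$. In particular $H^{2q}(X,\Q)$ is pure of type $(q,q)$. This proves a) and b).

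The first assertion of c) is II.3.2. For the second, $\pi_m(X)$ has no torsion if $m\leq4$. So let $m=2q-1$ or $m=2q$, with $q\geq3$. By V.1.2 b) and V.1.3, a self-map of $S$ of any positive degree acts on $\Phi(\cX)$ as an equivalence. So the groups $\pi_0\Phi(\cX)$ and $\pi_1\Phi(\cX)$ have no torsion. By $(**)$, an element of finite order of $\pi_m(X)$ is therefore the realization of a map $S^{m,q}\to X$. The quadric of dimension $m$ is equivalent to $S^{m,q}$ (see [ADF]), and II.3.2 applies. \qed

\vspace{2mm}

The tangent bundle can be prescribed as well.

\subsubsection{}{\bf Corollary.} {\em
Let $M$ be a closed $2$-connected smooth manifold whose homology is free and concentrated in even degrees. Then some $M\times\R^{2k}$ is diffeomorphic to a smooth affine variety with pure cohomology if and only if $M$ is formal and stably complex.}

\begin{proof}
The conditions are necessary by I.1.4 a). Conversely, let $X\simeq M$ be given by I.1.4 b). By IV.1.4 a), the reduced algebraic $K$-theory of $X$ is that of a wedge of spheres $S^{2q,q}$. So $K_0(X)\to K^0(X(\C))$ is onto. Replace $X$ by the total space of a suitable algebraic vector bundle. Then there is a homotopy equivalence $M\to X$ which preserves the stable tangent bundles.

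We finish by Mazur's argument [Ma]. For large $l$, this map is homotopic to an embedding of $M$ in $X\times\C^l$ with trivial normal bundle. The variety $X\times\C^l$ is the interior of a compact manifold with simply connected boundary. The complement of a tubular neighbourhood of $M$ in this manifold is a simply connected $h$-cobordism, hence a product.
\end{proof}

\subsubsection{}{\bf Remark. -- Cells of dimension two.}
The hypothesis $H_2(K)=0$ is used in both halves of the proof. A $2$-cell corresponds to a divisor, while II.2.2 needs codimension at least two. Also, a motivic complex with $2$-cells is not $2$-effective and need not be nilpotent, so IV.1.2 e) does not apply to it. We do not know whether I.1.4 holds for all even complexes.

\end{document}
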